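\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{definition} \newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\mix}{mix}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\renewcommand{\L}{\mathscr L}
\renewcommand{\H}{\mathscr H}
\numberwithin{equation}{section}

\title[Mixing, uniqueness and the Sard property]{Mixing, uniqueness and the Sard property for 2d autonomous vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how fast an autonomous Lipschitz divergence-free vector field on the two-dimensional torus can mix. The mixing scale, measured in mean square, is always at least $\exp(-C\sqrt t)$ for large $t$, and there is a $C^1$ field which brings every initial datum to the scale $\exp(-t^{1/2-o(1)})$. By the same method, uniqueness for the continuity equation holds for all autonomous planar divergence-free fields with modulus of continuity $\omega$ if and only if $\int_0 (r\omega(r))^{-1/2}dr=\infty$. Finally we obtain the exact modulus of continuity required in the Morse--Sard theorem, in all dimensions.
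\end{abstract}

\maketitle

\section{Introduction}
Let $b$ be a bounded divergence-free vector field on $\R^d$ or on $\T^d=\R^d/\Z^d$, and consider the continuity equation
\begin{equation}\label{E_CE}
\partial_t\rho+\mathrm{div}(\rho b)=0 .
\end{equation}
We ask what the modulus of continuity of $b$ says about the uniqueness of solutions, and about the speed at which they develop small scales. A \emph{modulus} is a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ which vanishes exactly at $0$. We write $f\in C^{k,\omega}$ if $f\in C^k$ and, on each compact set, $|D^kf(z)-D^kf(z')|\le C\omega(|z-z'|)$. Small scales are measured as follows.

\begin{definition}
Let $A_\e\rho(z)$ be the average of $\rho$ on the ball $B_\e(z)$. Given $\kappa\in(0,1)$, the \emph{mixing scale} of a nonzero $\rho\in L^2(\T^d)$ with zero mean is
\[
\mix_\kappa(\rho):=\inf\{\e>0:\|A_\e\rho\|_{L^2}\le\kappa\|\rho\|_{L^2}\}.
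\]
\end{definition}

This is the mean square version of the geometric mixing scale of Bressan \cite{Br}. The latter is defined with the $L^\infty$ norm, and it is not smaller when $|\rho|=1$.

For general vector fields both questions have sharp answers. Uniqueness holds under the Osgood condition $\int_0dr/\omega(r)=\infty$ \cite{AB}, which cannot be weakened for time dependent divergence-free fields \cite{CK}. For Lipschitz fields and regular data the mixing scale decays at most exponentially, and the same is true in $W^{1,p}$ with $p>1$ \cite{CDL}. Exponential mixing is achieved by time dependent Lipschitz fields on $\T^2$ \cite{ACM,ELM} and by an autonomous field on $\T^3$ \cite{JZ}.

\subsection{Autonomous fields in dimension two}
If $d=2$ and $b$ does not depend on time, then
\[
b=\nabla^\perp H=(-\partial_2H,\partial_1H)
\]
for a Hamiltonian $H:\R^2\to\R$, and orbits run along the level sets of $H$. For compactly supported fields in the plane this gives a lower bound $c/t$ on the mixing scale, with $c$ depending on the field \cite{BM}; see also \cite{HLZ}. On the torus $H$ need not be periodic and the orbits need not close. The flow can then be mixing \cite{Ko}, and examples with polynomial rates are known \cite{Fa}. To our knowledge the whole range between polynomial rates and the general exponential bound was open. Our first two results show that the answer is a stretched exponential with exponent $1/2$.

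\begin{theorem}\label{T_lower}
Let $\rho_0\in L^2(\T^2)$ be nonzero with zero mean and let $\kappa\in(0,1)$. There is $C=C(\rho_0,\kappa)$ such that, for every autonomous Lipschitz divergence-free field $b$ on $\T^2$ and every $t\ge0$, the solution of \eqref{E_CE} satisfies
\[
\min\big\{\mix_\kappa(\rho_t),\|\rho_t\|_{H^{-1}}\big\}\ge\exp\Big(-C\sqrt{1+t\Lip(b)}\Big).
\]
\end{theorem}

In particular an autonomous field needs $t\Lip(b)\ge c|\log\e|^2$ to mix half of the torus to a small scale $\e$ in the sense of Bressan. For time dependent fields $C|\log\e|$ is enough.

\begin{theorem}\label{T_mixer}
There are $c>0$ and an autonomous divergence-free field $b\in C^1(\T^2;\R^2)$ such that, for all $\rho_0$ and $\kappa$ as above,
\[
\mix_\kappa(\rho_t)\le\exp\Big(-\frac{c\sqrt t}{(\log t)^4}\Big)\qquad\text{for all sufficiently large }t.
\]
\end{theorem}

Theorem \ref{T_mixer} concerns the mean square scale. We do not claim this rate for the $H^{-1}$ norm or for the $L^\infty$ version of the mixing scale.

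Uniqueness in the autonomous planar case was characterized in \cite{ABC2} by a weak Sard property of $H$. In terms of the modulus of $b$, it was known to hold under the Osgood condition and to fail for a field which is H\"older continuous with every exponent below $1$ \cite{ABC1}. The next result closes this gap.

\begin{theorem}\label{T_unique}
Let $\omega$ be a modulus. Bounded weak solutions of \eqref{E_CE} are determined by their initial datum for every autonomous, compactly supported, divergence-free $b\in C^{0,\omega}(\R^2;\R^2)$ if and only if
\[
\int_0^1\frac{dr}{\sqrt{r\,\omega(r)}}=\infty .
\]
\end{theorem}

If $\omega(r)=r|\log r|^a$ near $0$, the condition reads $a\le2$, whereas the Osgood condition reads $a\le1$.

The estimate behind these results works in any dimension, and it determines the smoothness needed in the Morse--Sard theorem. The critical values of $f:\R^{m+k}\to\R^m$ form a null set if $f\in C^{k+1}$ \cite{Mo,Sa}, and this fails in $C^k$ \cite{Wh} and in $C^{k,\alpha}$ for $\alpha<1$ \cite{No1}. The hypothesis was lowered to $C^{k,1}$ by Bates \cite{Ba}, and by Norton \cite{No2} to maps with $D^kf$ in the Zygmund class. For Sobolev versions see \cite{BKK}.

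\begin{theorem}\label{T_Sard}
Let $m,k\ge1$ and let $\omega$ be a modulus. The critical values of every $f\in C^{k,\omega}(\R^{m+k};\R^m)$ form an $\L^m$-null set if and only if
\begin{equation}\label{E_cond}
\int_0^1\big(r^k\omega(r)\big)^{-\frac1{k+1}}\,dr=\infty .
\end{equation}
\end{theorem}

Zygmund functions have modulus $r|\log r|$, while \eqref{E_cond} allows $r|\log r|^{k+1}$.

Our starting point is the work of Marconi \cite{Ma}, where the regularity of the flow is read from the time that orbits take to cross a region, as a function of the level of $H$. It is shown there that this function is controlled when $|b|$ is bounded from below. It is also shown, by adapting a construction of \cite{ABC1}, that it can oscillate wildly when $b$ vanishes on a Cantor set. We make both statements quantitative. The new ingredient is a sharp bound on the flux which can reach the region where $b$ is small: for a Lipschitz field, the flux reaching $\{|b|\le e^{-K}\}$ from afar is $O(K^{-2})$. A square root threshold of a similar nature is known for harmonic measure \cite{JM}. The proof of Theorem \ref{T_mixer} also uses Kochergin's mechanism of mixing by delays along the orbits \cite{Ko} and, as in \cite{Ja}, a random choice of parameters.

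\section{Covering estimate near a closed set}\label{S_cover}
This section contains the geometric estimate on which all the positive results rest. Fix $n\ge2$ and a modulus $\omega$, and set
\[
\psi(r):=r^{n-2}\omega(r),\qquad\varphi(r):=r\psi(r),\qquad q(r):=\Big(\frac r{\omega(r)}\Big)^{1/n}.
\]
Let $\mu$ be the measure $\varphi(r)^{-1/n}dr=q(r)\,dr/r$ on $(0,\infty)$ and let $\Lambda(r,s):=\mu((r,s))$. By concavity $e(r):=r\omega'(r)/\omega(r)\in[0,1]$ a.e. Since $q'=\frac1n(1-e)\varphi^{-1/n}$, the function $q$ is nondecreasing and
\begin{equation}\label{E_q}
\Lambda(r,s)\le q(s)\log\frac sr,\qquad\mu\big(\{e<1/2\}\cap(0,s)\big)\le2n\,q(s).
\end{equation}

Let $S\subset\R^n$ be closed and nonempty, and let $d:=\dist(\cdot,S)$. The \emph{cost} of a finite family of segments is the sum of the integrals of $\psi(d)$ over them. Cubes are closed and parallel to the axes. The \emph{base} of a cube is the vertex with the smallest coordinates.

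\begin{definition}
A \emph{cell} of weight $\tau$ is a pair $(E,R)$, where $R$ is a cube and $E\subset S\cap R$, such that
\begin{enumerate}
\item the edges of $R$ have total cost at most $\tau$;
\item each point of $E$ is joined to the base of $R$ by a polygonal path of cost at most $\tau$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{P_cover}
Let $0<r<s$ and let $Q$ be a cube of side $s$. There are finitely many cells $(E_i,R_i)$, with sides at most $s$ and weights $\tau_i\ge\varphi(r)$, such that
\[
S\cap Q\subset\bigcup_iE_i\qquad\text{and}\qquad\sum_i\tau_i\le C(n)\,\frac{s^n}{\Lambda(r,s)^n}.
\]
\end{proposition}

\begin{proof}
Fix $r$. Let $M(s)$ be the supremum, over the cubes $Q$ of side $s$, of the infimum of $s^{-n}\sum\tau_i$ over the coverings of $S\cap Q$ by cells with the stated sides and weights. We prove that $M(s)\le C\lambda^{-n}$, where $\lambda:=\Lambda(r,s)$. We use a small constant $c=c(n)\le1/8$, fixed in Step 3, and a large constant $A=A(n,c)\ge1/c$.

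\smallskip\noindent\emph{Step 1}. If $Q$ meets $S$, then $d\le\sqrt n\,s$ on $Q$, and $(S\cap Q,Q)$ is a cell of weight $C_0\varphi(s)$ with $C_0=C_0(n)\ge1$. Hence $M(s)\le C_0q(s)^{-n}$. This proves the claim when $\lambda\le Aq(s)$, and by \eqref{E_q} this case includes $s\le2r$.

Assume now $\lambda>Aq(s)$, and define $s'\in(r,s)$ by $\Lambda(r,s')=\Lambda(s',s)=\lambda/2$. By \eqref{E_q} we have $s'\le s/2$. We will show that
\begin{equation}\label{E_rec}
M(s)\le C_1\lambda^{-n}+2^{-n-1}M(s'),\qquad C_1=C_1(n).
\end{equation}
The claim then follows by induction on $\lceil\log_2(s/r)\rceil$, with $C=\max\{C_0A^n,2C_1\}$.

\smallskip\noindent\emph{Step 2}. We select a level $g$ of the function $d$. Set $\ell_g:=c\lambda\varphi(g)^{1/n}$ and
\[
G:=\{g\in(s',s):\ g>2\sqrt n\,s',\ e(g)\ge1/2,\ \ell_g\le s\}.
\]
Where $\ell_g>s$ the density of $\mu$ is less than $c\lambda/s$. Together with \eqref{E_q}, this gives for $A$ large
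\[
\mu(G)\ge\frac\lambda2-q(s)\log(2\sqrt n)-2n\,q(s)-c\lambda\ge\frac\lambda4 .
\]
Denote by $3Q$ and $5Q$ the concentric dilations of $Q$, and let
\[
J(g):=\ell_g\Big(\H^{n-1}(5Q\cap\{d=g\})+\frac1{\varphi(g)}\int_{5Q\cap\{d<g\}}\psi(d)\,dx\Big).
\]
On $G$ we have $1/\varphi(g)\le2g^{2-n}\omega'(g)/\omega(g)^2$. Therefore $\int_{G\cap(u,\infty)}dg/\varphi(g)\le2/\psi(u)$ for every $u>0$. Since $\ell_g\,d\mu(g)=c\lambda\,dg$, the coarea formula and Fubini's theorem give $\int_GJ\,d\mu\le3c\lambda(5s)^n$. We can thus fix $g\in G$ with
\begin{equation}\label{E_J}
J(g)\le12c\,(5s)^n .
\end{equation}
Moreover $\ell_g=c\lambda g/q(g)\ge cAg\ge s'$, so there is an integer multiple $\ell$ of $s'$ in $[\ell_g/2,\ell_g]$.

\smallskip\noindent\emph{Step 3}. We select a grid $a+\ell\Z^n$, with $a\in[0,\ell)^n$. For $x$ in the interior of a grid cube $R$, let $\gamma(x)$ consist of the edges of $R$ and of the path from $x$ to the base of $R$ which changes the coordinates one at a time, in their natural order. It is connected, it is made of at most $C(n)$ segments of length at most $\ell$, and it lies in $5Q$ if $x\in3Q$. We call $x\in3Q\cap\{d<g\}$ \emph{bad} if
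\[
\gamma(x)\cap\{d=g\}\ne\emptyset\qquad\text{or}\qquad\int_{\gamma(x)}\psi(d)\mathbf 1_{\{d<g\}}>\varphi(g).
\]

We can write $\gamma(x)=x+\gamma_u$, where $u$ is the position of $x$ relative to the base of $R$. If $a$ is uniformly distributed in $[0,\ell)^n$, then so is $u$, for every $x$. For a segment $I$ of length at most $\ell$ and a compact set $\Gamma$, slicing along the lines parallel to $I$ gives
\[
\L^n(\{x:(x+I)\cap\Gamma\ne\emptyset\})\le\ell\,\H^{n-1}(\Gamma).
\]
For each $u$ we apply this inequality to the first alternative and Chebyshev's inequality to the second. We find that the mean over $a$ of the volume of the bad set is at most $C(n)J(g)$. By \eqref{E_J}, if $c=c(n)$ is small we can fix $a$ so that this volume is at most $2^{-n-1}s^n$.

\smallskip\noindent\emph{Step 4}. Consider the cubes $P$ of the finer grid $a+s'\Z^n$ which meet $S\cap Q$. They lie in $3Q\cap\{d<g\}$. Those whose interior consists of bad points have total volume at most $2^{-n-1}s^n$. We cover them according to the definition of $M(s')$, which produces the last term in \eqref{E_rec}.

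Any other $P$ has an interior point $x$ which is not bad. By connectedness $\gamma(x)\subset\{d<g\}$, so $\gamma(x)$ costs at most $\varphi(g)$. Every point of $P$ is joined to $x$ by a segment of cost at most $g\psi(g)=\varphi(g)$. Hence, if a cube $R$ of the coarse grid contains some of these cubes $P$, the points of $S$ in their union form with $R$ a cell of weight $2\varphi(g)$. There are at most $(3s/\ell)^n$ such cubes $R$, so the total weight is at most
\[
2\varphi(g)(6s/\ell_g)^n=2(6/c)^ns^n\lambda^{-n}.
\]
This proves \eqref{E_rec}.
\end{proof}

\section{Lower bound on the mixing scale}
Here we derive Theorem \ref{T_lower}. Let $X$ be the flow of a divergence-free field $b\in C^1(\T^2;\R^2)$, and let $\Gamma$ be a segment with unit normal $\mathbf n$. The map $(\tau,z)\mapsto X(-\tau,z)$ on $[0,t]\times\Gamma$ has Jacobian $|b(z)\cdot\mathbf n|$, so
\begin{equation}\label{E_sweep}
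\L^2\big(\{z:X([0,t],z)\cap\Gamma\ne\emptyset\}\big)\le t\int_\Gamma|b\cdot\mathbf n|\,d\H^1 .
\end{equation}
The first lemma is an infinitesimal form of the crossing time estimate of \cite{Ma}.

\begin{lemma}\label{L_DX}
Let $\Lip(b)\le1$, and assume that $0<u\le|b|\le U$ on $X([0,t],z)$. Then $|DX(t,z)|\le2(1+t)(U/u)^2$.
\end{lemma}

\begin{proof}
Let $|w_0|=1$. Along the orbit both $b$ and $w:=DX(\cdot,z)w_0$ solve $\dot w=Db\,w$. Write $w=ab+h\,b^\perp/|b|^2$, so that $a$ measures the delay and $h$ the change of level. Since $Db$ is trace free, $h=w\cdot b^\perp$ is constant, and $|h|\le U$. Differentiating $a=w\cdot b/|b|^2$ we get
\[
\dot a=h\,\frac{(Db\,b^\perp)\cdot b+(Db\,b)\cdot b^\perp}{|b|^4}.
\]
Hence $|a(t)|\le1/u+2tU/u^2$, and we conclude from $|w|\le U|a|+|h|/u$.
\end{proof}

\begin{proposition}\label{P_flow}
There is an absolute constant $C$ such that, for every autonomous Lipschitz divergence-free $b$ on $\T^2$, every $t\in\R$, $\e\in(0,1/2)$ and $|w|\le\e$,
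\[
\L^2\Big(\big\{z\in\T^2:\dist\big(X(t,z+w),X(t,z)\big)>C\e^{1/14}\big\}\Big)\le C\,\frac{|t|\Lip(b)}{|\log\e|^2}.
\]
\end{proposition}

\begin{proof}
After rescaling time and mollifying, it suffices to obtain the bound $Ct/|\log\e|^2$ for $t>0$ and smooth $b$ with $\Lip(b)\le1$. We may assume that $\e$ is small and that $t\le|\log\e|^2$, since otherwise the claim holds for large $C$. Set
\[
N:=\lfloor\e^{-1/14}\rfloor,\qquad s:=1/N,\qquad r:=s^2,\qquad v:=r^2,\qquad S:=\{|b|\le v\}\subset\R^2 .
\]
If $S\ne\emptyset$, we divide $[0,1]^2$ into $N^2$ squares of side $s$ and apply Proposition \ref{P_cover} to each of them, with $n=2$ and $\omega$ equal to the identity. Then $\Lambda(r,s)=\log N$, $\tau_i\ge v$ and $|b|\le v+d$. We obtain squares $R_i$ of side at most $s$ which cover $S$ on the torus and satisfy
\[
\sum_i\int_{\partial R_i}|b|\,d\H^1\le5\sum_i\tau_i\le\frac C{|\log\e|^2}.
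\]
If $S=\emptyset$ we take no squares. By \eqref{E_sweep}, the set $B$ of the points whose orbit meets some $\partial R_i$ during $[0,t]$ has measure at most $Ct/|\log\e|^2$.

During $[0,t]$, the orbit of a point $z\notin B$ either stays in one square $R_i$ or avoids all of them. In the second case its speed exceeds $v$. As long as all the orbits issued from $\overline B_\e(z)$ remain within $v/2$ of it, their speed is at least $v/2$. The oscillation of $|b|$ is at most $1$, so Lemma \ref{L_DX} applies to them with $U/u\le3/v$. Their distance from the orbit of $z$ is then at most
\[
18(1+t)v^{-2}\e<v/2,
\]
where we used $v^3\ge\e^{6/7}$. By continuity this bound persists up to time $t$.

Let now $z,z+w\notin B$. If one of the two points is in the second case, their images are within $v/2$. Otherwise they are within $\e+2\sqrt2\,s$. Both quantities are at most $C\e^{1/14}$.
\end{proof}

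\begin{proof}[Proof of Theorem \ref{T_lower}]
We have $\rho_t=\rho_0\circ X(-t)$, and the flow preserves the measure. For every Lipschitz function $f$, Proposition \ref{P_flow} gives
\[
\|\rho_t-A_\e\rho_t\|_{L^2}\le2\|\rho_0-f\|_{L^2}+C\Lip(f)\,\e^{1/14}+C\|f\|_{L^\infty}\frac{\sqrt{t\Lip(b)}}{|\log\e|}.
\]
We choose $f$ close to $\rho_0$, and then $C'=C'(\rho_0,\kappa)$ large. The right hand side is then less than $(1-\kappa)\|\rho_0\|_{L^2}$ for all $\e\le\exp(-C'\sqrt{1+t\Lip(b)})$. For these $\e$ we get $\|A_\e\rho_t\|_{L^2}>\kappa\|\rho_t\|_{L^2}$, which is the bound on $\mix_\kappa$. The Fourier multiplier of $A_\e$ at the frequency $\xi$ is at most $C/(\e|\xi|)$ in absolute value. Hence $\|A_\e\rho_t\|_{L^2}\le C\e^{-1}\|\rho_t\|_{H^{-1}}$, and the second bound follows.
\end{proof}

\section{Sard property and uniqueness}
We now show that the conditions in Theorems \ref{T_Sard} and \ref{T_unique} are sufficient. Their necessity is proved in Section \ref{S_ex}.

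\begin{proof}[Proof of sufficiency in Theorem \ref{T_Sard}]
Let $n:=k+1$, so that \eqref{E_cond} reads $\Lambda(0,1)=\infty$.

\smallskip\noindent\emph{Case $m=1$}. The statement is local, so we assume that $f$ has compact support. Let $S$ be the set where $Df,\dots,D^kf$ all vanish. Taylor's formula gives $|\nabla f|\le C\psi(d)$. Hence $f(E)$ lies in an interval of length $2C\tau$ for every cell $(E,R)$ of weight $\tau$. By Proposition \ref{P_cover}, every unit cube $Q$ satisfies
\[
\L^1(f(S\cap Q))\le C\Lambda(r,1)^{-n}\to0\qquad\text{as }r\to0.
\]

At a critical point outside $S$, some partial derivative of order between $1$ and $k-1$ vanishes and has nonzero gradient. These points therefore lie on countably many $C^1$ hypersurfaces. By Morse's decomposition theorem \cite{Mo}, the critical set of a $C^k$ function is a countable union of sets on each of which $f(y)-f(x)=o(|y-x|^k)$ as $y\to x$. A subset of such a set with finite $\H^k$ measure has null image, by the definition of Hausdorff measure. Since hypersurfaces have dimension $k$, this settles the case $m=1$.

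\smallskip\noindent\emph{Case $m\ge2$}. Near a point where $Df$ has rank $m-1$, a change of variables of class $C^{k,\omega}$ and a permutation of the components give $f(u,x)=(u,f_u(x))$, with $u\in\R^{m-1}$ and $x\in\R^n$. The critical values of this map form a null set, by the first case and Fubini's theorem.

It remains to consider the set $\Sigma$ where the rank is at most $m-2$. By \cite[3.4.3]{Fe}, a $C^k$ map on $\R^{m+k}$ sends the points of rank at most $j$ to an $\H^{j+(m+k-j)/k}$-null set. For $j=m-2$ and $k\ge2$ this exponent is at most $m$. If $k=1$, a small cube of side $r$ which meets a bounded part $\Sigma'$ of $\Sigma$ has image of measure at most $Cr^{m-2}(r\omega(r))^2$. Thus $\L^m(f(\Sigma'))\le C\omega(r)^2/r$, and \eqref{E_cond} forces $\liminf_{r\to0}\omega(r)^2/r=0$.
\end{proof}

The link with the continuity equation is the following theorem.

\begin{theorem}[\cite{ABC2}]\label{T_ABC}
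Let $H:\R^2\to\R$ be Lipschitz with compact support and let $b=\nabla^\perp H$. Let $S$ be the set where $\nabla H$ vanishes or does not exist, and let $E^*$ be the union of the connected components of positive length of the level sets of $H$. Bounded weak solutions of \eqref{E_CE} are determined by their initial datum if and only if the measure $H_\sharp(\L^2\llcorner(S\cap E^*))$ is singular with respect to $\L^1$.
\end{theorem}

Under the condition of Theorem \ref{T_unique}, Theorem \ref{T_Sard} with $m=k=1$ shows that $H(S)$ is a null set. The measure above is concentrated on $H(S)$, so uniqueness holds.

\section{Examples}\label{S_ex}
We complete the proofs of Theorems \ref{T_unique} and \ref{T_Sard}, and then prove Theorem \ref{T_mixer}. Points of the plane are written $z=(x,y)$.

\subsection{Construction of $H_j$}\label{Ss_H}
The following block is a variant of those in \cite{ABC1,Ma}. Its four squares take almost all of the area and almost all of the flux.

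\begin{lemma}\label{L_block}
Let $0<\delta\le1/100$ and $\sigma:=1/2-2\delta$. There is a smooth $B_\delta:\R^2\to\R$, equal to $y$ outside a compact subset of $(0,1)^2$, such that
\begin{enumerate}
\item $\partial_yB_\delta>0$, $|\nabla B_\delta|\le C\delta^{-1}$ and $|D^2B_\delta|\le C\delta^{-2}$;
\item $B_\delta-\sigma y$ is constant on each square $Q_{il}:=(i/2+\delta,l/2+\delta)+[0,\sigma]^2$, $i,l\in\{0,1\}$, and the four intervals $B_\delta(Q_{il})$ are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i,l\in\{0,1\}$ set
\[
F_i(y):=\frac{2l+i}4+\delta+\sigma\Big(y-\frac l2-\delta\Big)\qquad\text{for }y\in\Big[\frac l2+\delta,\frac{l+1}2-\delta\Big],
\]
and $F_i(y):=y$ outside $(0,1)$. Three gaps of length $\delta$ or $2\delta$ remain, and across each of them $F_i$ must increase by an amount between $\delta/2$ and $1$. We fill them smoothly, with $F_i(y)=y$ near $0$ and $1$, $0<F_i'\le C\delta^{-1}$ and $|F_i''|\le C\delta^{-2}$. Let $\chi_i\in C_c^\infty((\frac i2,\frac{i+1}2);[0,1])$ be equal to $1$ on $[\frac i2+\delta,\frac{i+1}2-\delta]$, with $|\chi_i'|\le C\delta^{-1}$ and $|\chi_i''|\le C\delta^{-2}$. Then
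\[
B_\delta(x,y):=y+\sum_{i=0,1}\chi_i(x)(F_i(y)-y)
\]
has the required properties.
\end{proof}

Given numbers $\delta_j\in(0,1/100]$, let $s_j:=\prod_{i<j}(1/2-2\delta_i)$. We start from $H_0:=y$ and from the square $[0,1]^2$ of generation $0$. On each square $z_0+[0,s_j]^2$ of generation $j$ we have $H_j=H_j(z_0)+s_j(y-y_0)$, and there we set
\begin{equation}\label{E_insert}
H_{j+1}(z):=H_j(z_0)+s_j^2\,B_{\delta_j}\Big(\frac{z-z_0}{s_j}\Big).
\end{equation}
Elsewhere $H_{j+1}:=H_j$. The rescaled copies of the $Q_{il}$ are the squares of generation $j+1$.

Each $H_j$ is smooth and $\partial_yH_j>0$. It maps the $4^j$ squares of generation $j$ onto disjoint intervals of length $s_j^2$, and later steps do not change these images. Since each step takes place where $H_j$ is affine,
\begin{equation}\label{E_D2}
|D^2H_j|\le C\max_{i<j}\delta_i^{-2}.
\end{equation}

\subsection{Failure of the Sard property}\label{Ss_Sard}
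Let $n=k+1$ and assume $\Lambda(0,1)<\infty$. For $\theta>0$ define $g_j$ by $\varphi(g_j)=(\theta2^{-j})^n$. Since $\varphi(g/2)\ge2^{-n}\varphi(g)$, we have $g_{j+1}\le g_j/2$. Hence $\Lambda(g_{j+1},g_j)\ge2^jg_j/(2\theta)$, and we can fix $\theta$ so small that
\begin{equation}\label{E_sum}
\sum_{j\ge0}2^jg_j\le\frac1{100}.
\end{equation}
We will use the following consequence of concavity:
\begin{equation}\label{E_mod}
|u|\le\omega(g)\ \text{ and }\ |Du|\le\frac{\omega(g)}g\quad\Longrightarrow\quad|u(z)-u(z')|\le2\omega(|z-z'|).
\end{equation}

The example is of Whitney type \cite{Wh}. Starting from $[0,1]^n$, divide each cube of generation $j$ into $2^n$ equal cubes and remove from each of them a collar of width $g_j$. This gives the cubes $P$ of generation $j+1$, which are nonempty by \eqref{E_sum}. We number the children of each cube by $i(P)\in\{0,\dots,2^n-1\}$. Let $\chi_P$ be equal to $1$ near $P$ and supported in the interior of the union of $P$ and its collar, with $|D^l\chi_P|\le Cg_j^{-l}$ for $l\le n$. Set
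\[
f:=\sum_{j\ge0}f_j,\qquad f_j:=2^{-n(j+1)}\sum_{P\text{ of generation }j+1}i(P)\chi_P .
\]
Then $|D^lf_j|\le C\varphi(g_j)g_j^{-l}$, and the supports of the $Df_j$ are disjoint. Thus the series converges in $C^k$. By \eqref{E_mod} each $D^kf_j$ has modulus $C\omega$. At most two terms contribute to an increment of $D^kf$, so $f\in C^{k,\omega}$. On the limit Cantor set $Df=0$, and $f$ takes there every value in $[0,1]$. For $m\ge2$ we use the map $(u,x)\mapsto(u,f(x))$. Theorem \ref{T_Sard} is proved.

\subsection{Failure of uniqueness}
Let $n=2$ and $\Lambda(0,1)<\infty$. We take $g_j$ as above and apply Section \ref{Ss_H} with $\delta_j:=2^jg_j$. By \eqref{E_sum} we have $2^{-j-1}\le s_j\le2^{-j}$. Therefore
\[
s_j/\delta_j\le C\omega(g_j),\qquad\delta_j^{-2}\le C\omega(g_j)/g_j,
\]
and by \eqref{E_mod} the function $u_j:=\nabla(H_{j+1}-H_j)$ has modulus $C\omega$. Let $C_j$ be the union of the squares of generation $j$. For $l\ge j$ we have $H_l=H_j$ outside $C_j$ and $|\nabla H_l|\le C\omega(g_j)$ on $C_j$. Hence $H_l$ converges in $C^1$ to a function $H$ whose gradient vanishes on $C_\infty:=\bigcap C_j$. Note that $\L^2(C_\infty)\ge1/4$.

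We check that $H\in C^{1,\omega}$. Given $z\ne z'$, let $j$ be the last generation in which one square contains both points; if there is none, set $j=-1$ and $u_{-1}=0$. For $i<j$ we have $u_i(z)=u_i(z')$. The terms $u_j$ and $u_{j+1}$ have modulus $C\omega$. The remainder $\nabla H-\nabla H_{j+2}$ is bounded by $C\omega(g_{j+2})$ and vanishes outside $C_{j+2}$. If one of the two points lies in $C_{j+2}$, then $|z-z'|\ge\delta_{j+1}s_{j+1}\ge g_{j+2}$. So in all cases $|\nabla H(z)-\nabla H(z')|\le C\omega(|z-z'|)$.

Since $H$ is nondecreasing in $y$, each of its level sets in $[0,1]^2$ meets every segment $\{x\}\times[0,1]$ in a nonempty interval. Being compact, it is connected, and it has positive length. Each square of generation $j$ is mapped onto an interval whose length equals its area, and these intervals are disjoint. For every interval $I$ we thus have $\L^2(C_\infty\cap H^{-1}(I))\le\L^1(I)+2s_j^2$ for all $j$. It follows that $H_\sharp(\L^2\llcorner C_\infty)$ is nonzero and absolutely continuous. We multiply $H$ by a smooth cutoff equal to $1$ near $[0,1]^2$ and apply Theorem \ref{T_ABC}. This concludes the proof of Theorem \ref{T_unique}.

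\subsection{Construction of the mixing field}
From now on $k\ge k_0$ is a large integer. We use the parameters
\[
K_k=2^k,\quad\ell_k=\frac1{2k^2},\quad T_k=k^34^k,\quad\Phi_k=\frac{\ell_k^2}{T_k},\quad t_k=k^84^k,\quad\e_k=2^{-K_k/2}.
\]
Let $I_k:=[\frac1k,\frac1k+\ell_k]$ and $U_k:=[\frac14,\frac14+\ell_k]\times I_k$. Choose smooth functions $F,\zeta:\R\to\R$ such that $F(y)-y$ and $\zeta(x)-x$ are $1$-periodic and
\begin{enumerate}
\item $F'=\Phi_k/\ell_k$ on $I_k$, and $F'>0$ outside $\Z$;
\item $\zeta=0$ on $[\frac14,\frac12]$, and $\zeta'>0$ outside $[\frac14,\frac12]+\Z$.
\end{enumerate}
This is possible because $\Phi_k$ decays exponentially, while the gaps between the $I_k$ have length of order $k^{-2}$. Let $\alpha$ be the golden mean. We obtain $H$ by modifying $F(y)-\alpha\zeta(x)$ inside the squares $U_k$, periodically.

Fix a nonzero $\chi\in C_c^\infty((0,1);[0,1])$. Fix also a smooth $p:\R\to\R$ supported in $[0,1]$, with $|p'|\le1/2$ and $p'\ne0$ a.e. in $(0,1)$. For $\xi\in[0,1]$ define $W_\xi$ by
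\[
W_\xi\big(x,h+\xi\chi(x)p(h)\big)=h .
\]
Then $W_\xi$ is smooth, $W_\xi=y$ outside $[0,1]^2$, $\partial_yW_\xi\ge2/3$ and $|D^2W_\xi|\le C$.

We perform $K_k$ steps of Section \ref{Ss_H} with $\delta_j\equiv1/(kK_k)$. In each square $P$ of generation $K_k$ we apply \eqref{E_insert} once more, with $W_{\xi_P}$ in place of $B_{\delta_j}$. Call the result $H^{(k)}$. With $z_k$ the base of $U_k$, we set
\[
H(z):=F(1/k)+\Phi_kH^{(k)}\Big(\frac{z-z_k}{\ell_k}\Big)\qquad\text{for }z\in U_k .
\]
The copies in $U_k$ of the squares $P$ are called its \emph{final squares}. The parameters $\xi_P$, for all $P$ and $k$, are independent and uniformly distributed in $[0,1]$.

By \eqref{E_D2}, on $U_k$ we have $|D^2H|\le C(kK_k)^2/T_k=C/k$. The modifications have disjoint supports and tend to $0$ in $C^2$. Hence $b:=\nabla^\perp H$ is a divergence-free field of class $C^1$ on $\T^2$, bounded uniformly in the parameters. We write $Z_t:=X(-t,\cdot)$, so that $\rho_t=\rho_0\circ Z_t$. Below, orbits are those of $Z$, whose horizontal velocity is $\partial_yH\ge0$.

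\subsection{Levels and crossing times}
We call $H(z)\in\R/\Z$ the \emph{label} of a point $z\in[0,1)\times\T^1$. For every $\eta>0$ there is $c_\eta>0$, independent of the parameters, such that $\partial_yH\ge c_\eta$ where $\dist(y,\Z)\ge\eta$. Thus every Borel set $E$ of labels satisfies
\begin{equation}\label{E_labels}
\L^2\big(\{z:H(z)\in E,\ \dist(y,\Z)\ge\eta\}\big)\le\L^1(E)/c_\eta .
\end{equation}

On $\R^2$ the function $H$ is strictly increasing in $y$ and has countably many critical values. Every other level set is a graph over the whole $x$ axis and is a single orbit. At each turn around the torus, that is at each crossing of $\{x=0\}$, the label increases by $\alpha$. If $\mathcal T(h)$ is the duration of a turn with label $h$, then $\int_0^1\mathcal T=1$ by the coarea formula. Up to null sets, $Z$ is the special flow over the rotation by $\alpha$ with roof $\mathcal T$. In particular it is ergodic for every choice of the parameters.

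We will use two standard properties of $\alpha$. First, $\dist(j\alpha,\Z)\ge c/j$ for $j\ge1$. Second, there is an integer $n_k\le C/\Phi_k$ such that, for every $h$, the points $h+j\alpha$ with $0\le j\le n_k$ meet every interval of length $\Phi_k$.

A turn passes through $U_k$ exactly when its label is in $J_k:=H(U_k)$, an interval of length $\Phi_k$. It passes through a final square $P$ exactly when its label is in $H(P)$. The $4^{K_k}$ intervals $H(P)\subset J_k$ are disjoint and do not depend on the parameters. Their common length $\beta_k$ satisfies
\[
\beta_k\le4^{-K_k},\qquad\L^2(P)=T_k\beta_k,\qquad4^{K_k}\beta_k=\Phi_k\Big(1-\frac4{kK_k}\Big)^{2K_k}\ge\Phi_k\Big(1-\frac8k\Big).
\]
Let $\hat h\in[0,1]$ be the relative position of $h$ in $H(P)$. On the level $\hat h$ of $W_\xi$ we have $1/\partial_yW_\xi=1+\xi\chi(x)p'(\hat h)$. The time needed to cross $P$ with label $h$ is therefore
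\begin{equation}\label{E_delay}
T_k+a(h)\,\xi_P,\qquad a(h):=T_k\,p'(\hat h)\int\chi .
\end{equation}
Let $J_k'$ be the set of the $h\in\bigcup_PH(P)$ with $|p'(\hat h)|\ge T_k^{-1/2}$. Then $\L^1(J_k\setminus J_k')=o(\Phi_k)$, and $c\sqrt{T_k}\le|a|\le T_k$ on $J_k'$.

\subsection{Estimate on the mixing scale}
Fix $f\in C(\T^2)$ with zero mean and $|f|\le1$. For $t\in[t_k,t_{k+1}]$ let
\[
V_k(t):=\|A_{\e_k}(f\circ Z_t)\|_{L^2}^2=\int f(Z_tz)f(Z_tz')\,d\nu_k(z,z').
\]
Here $\nu_k$ is a probability measure on $\T^2\times\T^2$ with both marginals equal to $\L^2$ and with density at most $\e_k^{-2}=2^{K_k}$. For $M>0$ set $f_M:=\frac1M\int_0^Mf\circ Z_s\,ds$. We denote by $\E_k$ the expectation with respect to the parameters of $U_k$, all the others being frozen.

\begin{lemma}\label{L_mean}
For fixed $f$ and $M$ we have $\E_kV_k(t)\le\|f_M\|_{L^1}+o(1)$ as $k\to\infty$, uniformly in $t\in[t_k,t_{k+1}]$ and in all the parameters.
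\end{lemma}

\begin{proof}
\emph{Step 1}. We show that most orbits cross a final square of $U_k$ before time $t_k$. Compute $\mathcal T$ with the parameters of $U_k$ set to $0$. Call a label $h$ \emph{good} if
\[
h\notin J_k,\qquad h+j\alpha\notin J_k\setminus J_k'\ \text{ for }0\le j\le n_k,\qquad\sum_{j=0}^{n_k}\mathcal T(h+j\alpha)\le\frac{t_k}2,
\]
and if it is not a critical value. Since $n_k/t_k\le C/k$, the other labels have measure at most
\[
\Phi_k+(n_k+1)\,o(\Phi_k)+2(n_k+1)/t_k=o(1).
\]
Let $z$ have a good label. During its first passage through $U_k$, the orbit of $z$ crosses exactly one final square $P(z)$, with a label in $J_k'$. By \eqref{E_delay} it leaves $P(z)$ before time $t_k/2+T_k<t_k$. Neither the set of such points nor $P(z)$ depends on the parameters of $U_k$.

Up to time $3t_{k+1}$ an orbit makes at most $N_k:=\lceil Ct_{k+1}\rceil$ turns. For large $k$ we have $c/N_k>\beta_k$, so the orbit of $z$ does not return to $P(z)$ before that time.

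\smallskip\noindent\emph{Step 2}. We show that most nearby orbits miss $P(z)$. Fix $\eta>0$. Call a pair $(z,z')$, with $z'=(x',y')$, \emph{good} if $z$ has a good label, $\dist(y',\Z)\ge\eta$, and
\[
H(z')+j\alpha\notin H(P(z))\qquad\text{for }0\le j\le N_k .
\]
For large $k$ the second condition gives $z'\notin U_k$, so the set of good pairs does not depend on the parameters of $U_k$. We apply \eqref{E_labels} to $z$, and then to $z'$ with $z$ fixed. The pairs which are not good have $\nu_k$-measure at most
\[
4\eta+\frac{o(1)}{c_\eta}+\frac{2^{K_k}(N_k+1)\beta_k}{c_\eta}=4\eta+o(1).
\]

\smallskip\noindent\emph{Step 3}. Let $(z,z')$ be good, and freeze all the parameters except $\xi:=\xi_{P(z)}$. The point $Z_tz'$ does not depend on $\xi$. Let $\gamma$ be the orbit of $z$ for $\xi=0$. Changing $\xi$ does not move the point where this orbit leaves $P(z)$. By \eqref{E_delay} and Step 1,
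\[
Z_{t+s}z=\gamma(t+s-a\xi)\qquad\text{for }s\in[0,M],
\]
where $a$ does not depend on $\xi$ and $c\sqrt{T_k}\le|a|\le T_k$. A translation in $\xi$ gives
\[
\Big|\int_0^1f(Z_{t+s}z)\,d\xi-\int_0^1f(Z_tz)\,d\xi\Big|\le\frac{2M}{|a|}.
\]
We multiply by $f(Z_tz')$, average over $s\in[0,M]$ and over the other parameters of $U_k$, and integrate with respect to $\nu_k$. Using Step 2 we find
\[
\E_kV_k(t)\le\E_k\int f_M(Z_tz)f(Z_tz')\,d\nu_k+8\eta+o(1)\le\E_k\|f_M\|_{L^1}+8\eta+o(1).
\]
By \eqref{E_sweep}, the parameters of $U_k$ affect $f_M$ only on a set of measure at most $\ell_k^2+M\Phi_k$. Hence $\E_k\|f_M\|_{L^1}=\|f_M\|_{L^1}+o(1)$. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_mixer}]
Let $t\in[t_k,t_{k+1}]$. Orbits enter a final square $P$ of $U_k$ through its left side, where the flux is $\beta_k$. By \eqref{E_sweep}, changing $\xi_P$ affects $Z_t$ on a set of measure at most $(T_k+t)\beta_k\le2t\beta_k$. It therefore changes $V_k(t)$ by at most $8t\beta_k$. The Efron--Stein inequality gives
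\[
\E_k|V_k(t)-\E_kV_k(t)|^2\le4^{K_k}(8t\beta_k)^2\le64\,t_{k+1}^2\,4^{-K_k}.
\]
Thus the probability that $|V_k(t)-\E_kV_k(t)|>1/k$ for some $t\in[t_k,t_{k+1}]\cap k^{-1}\Z$ is at most $Ck^3t_{k+1}^34^{-K_k}$. These bounds are summable in $k$. Moreover $V_k$ oscillates by $o(1)$ on intervals of length $1/k$, because $f$ is uniformly continuous and $b$ is bounded. By the Borel--Cantelli lemma and Lemma \ref{L_mean}, almost surely
\[
\limsup_{k\to\infty}\ \sup_{t\in[t_k,t_{k+1}]}V_k(t)\le\|f_M\|_{L^1}\qquad\text{for every }M>0 .
\]
The right hand side tends to $0$ as $M\to\infty$, by the ergodic theorem.

We fix parameters for which this holds for a countable family of functions $f$ whose span is dense among the $L^2$ functions with zero mean. The operators $f\mapsto A_\e(f\circ Z_t)$ are contractions of $L^2$. Hence for every $\rho_0\in L^2(\T^2)$ with zero mean
\[
\sup_{t\in[t_k,t_{k+1}]}\|A_{\e_k}\rho_t\|_{L^2}\to0 .
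\]
For large $k$ and $t\in[t_k,t_{k+1}]$ we conclude that $\mix_\kappa(\rho_t)\le2^{-K_k/2}$. On this interval $\log t\ge k$ and $\sqrt t\le2(k+1)^4K_k$, so $K_k\ge c\sqrt t/(\log t)^4$. This proves the theorem.
\end{proof}

\end{document}
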